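\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{dfn}{\medskip\refstepcounter{thm}\noindent{\bf Definition \thethm\ }}{\medskip}
\newenvironment{proof}[1][Proof]{\medskip\noindent{\it #1.\ }}{\hfill$\square$\medskip}
\numberwithin{equation}{section}
\def\Re{\mathop{\rm Re}}
\def\Im{\mathop{\rm Im}}
\def\dv{\mathop{\rm div}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\d{{\rm d}}
\def\pd{\partial}
\def\om{\omega}
\def\Om{\Omega}
\def\la{\lambda}
\def\ep{\epsilon}
\def\hb{\hbar}
\def\cO{{\mathcal O}}
\begin{document}
\title{Complete special Lagrangian 3-folds in $\C^3$\\ with arbitrary topology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper determines which 3-manifolds can be immersed in $\C^3$ as complete special Lagrangian submanifolds (SL 3-folds). Such a manifold is orientable, because it is calibrated, and noncompact, because it is minimal. We shall show that there are no other restrictions.

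Many complete examples are known. They come from symmetry, from an ansatz such as the ruled 3-folds of Harvey and Lawson \cite{HL}, Borisenko \cite{Bo}, Bryant \cite{Br} and Joyce \cite{Jo}, or from gluing such pieces together, and their topology reflects the construction. For minimal surfaces one can do much better, by combining the Weierstrass representation with Runge's approximation theorem. The SL equation in dimension 3 is genuinely nonlinear, and has no such representation.

Our first main result, Theorem \ref{proper}, says that {\it every connected, noncompact, oriented $3$-manifold $M$ admits a proper SL immersion into $\C^3$}. Its Liouville class in $H^1(M,\R)$ may be prescribed. The result is also a Runge theorem for the SL equation. If $K\subset M$ is a compact domain whose complement has no relatively compact component, then an SL immersion of $K$ can be approximated by proper SL immersions of $M$ if and only if its Liouville class extends to $M$.

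Our second main result, Theorem \ref{bounded}, says that {\it every such $M$ also admits a complete SL immersion into $\C^3$ with bounded image}, with the same approximation property. This solves the Calabi--Yau problem for immersed SL 3-folds, in every topological type.

Both theorems depend on a way of moving the boundary of a compact SL 3-fold a prescribed distance while hardly changing its interior. We foliate part of the boundary by curves, and through each curve we pass a large {\it ruled} SL 3-fold, which we call a sheet. This is possible because ruled SL 3-folds are governed by linear equations. We then continue the given 3-fold as a tight spiral which runs through all the sheets in turn, and correct the spiral to an exact solution.

We fix notation in \S\ref{s2} and review earlier work in \S\ref{s3}. Section \ref{s4} shows how to attach thin pieces to an SL 3-fold, and \S\ref{s5} constructs the sheets. The spiral is built in \S\ref{s6}, which contains most of the analysis. The main results are proved in \S\ref{s7}, and \S\ref{s8} gives some examples.

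\section{Special Lagrangian immersions in $\C^3$}
\label{s2}

Give $\C^3$ its Euclidean metric $g$, the K\"ahler form $\om(u,v)=g(iu,v)$, the primitive $\la=\frac12\om(z,\d z)$ of $\om$, and the 3-form $\Om=\d z_1\wedge\d z_2\wedge\d z_3$. A {\it domain} in a 3-manifold is a compact 3-dimensional submanifold with smooth boundary.

\begin{dfn}
An immersion $F$ of an oriented 3-manifold $M$ into $\C^3$ is {\it special Lagrangian} if $F^*\om=0$, $F^*\Im\Om=0$ and $F^*\Re\Om>0$. Its {\it Liouville class} is $[F^*\la]\in H^1(M,\R)$. It is {\it complete} if $F^*g$ is complete. Proper immersions are complete.
\end{dfn}

An SL immersion of class $C^1$ is real analytic in suitable charts \cite[\S III.2]{HL}. For any maps $F,V:M\to\C^3$ we have
\begin{align}
(F+V)^*\la&=F^*\la+\om(V,\d F)+\tfrac12\om(V,\d V)+\tfrac12\d\bigl(\om(F,V)\bigr),\label{liou}\\
(F+V)^*\Im\Om&=F^*\Im\Om+\d\bigl(\Im\Om(V,\d F,\d F)\bigr)+Q(\d F,\d V).\label{vol}
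\end{align}
Here $\Im\Om(V,\d F,\d F)$ means the pull-back by $F$ of the contraction of $V$ with $\Im\Om$, and $Q$ is a polynomial whose terms are quadratic or cubic in $\d V$. At a point where the tangent plane of $F$ is special Lagrangian,
\begin{equation}
\Im\Om(V,\d F,\d F)=-*\om(V,\d F).\label{star}
\end{equation}
We write $\Delta=\dv\,\mathrm{grad}$.

Let $0\ne e\in\C^3$, and let $e^\perp\cong\C^2$ be its Hermitian complement. There is an orthogonal complex structure $J_e$ on $e^\perp$ such that the SL planes containing $e$ are those with an oriented basis $e,v,J_ev$ for some $0\ne v\in e^\perp$. For $e=(1,0,0)$ it is $J_e(0,a,b)=(0,-\bar b,\bar a)$.

On a manifold with boundary, a sufficiently good approximate solution can always be corrected.

\begin{prop}\label{ift}
Let $N$ be a compact oriented Riemannian $3$-manifold with no closed component. There are constants $k,\Lambda_0$ such that the following holds for $\Lambda\ge\Lambda_0$. Suppose $F:N\to\C^3$ is smooth, with $\|F\|_{C^5}\le\Lambda$, $|\d F(v)|\ge|v|/\Lambda$ and $F^*\Re\Om>0$. Suppose $\beta$ is a smooth $1$-form with $F^*\la-\beta$ closed, and
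\[
\|\beta\|_{C^4}+\|F^*\Im\Om\|_{C^3}\le\Lambda^{-k}.
\]
Then there is an SL immersion $F':N\to\C^3$ with $\|F'-F\|_{C^1}\le1/\Lambda$ and Liouville class $[F^*\la-\beta]$.
\end{prop}

\begin{proof}
Below, $C$ denotes exponents independent of $k$. As $F^*\om=\d\beta$, the tangent planes of $F$ lie within $\Lambda^{C-k}$ of SL planes. Let $E_x$ be the Lagrangian plane nearest to $i\,\d F(T_xN)$. For sections $V$ of $E$ the 1-form $\om(V,\d V)$ involves no derivatives of $V$, since $E$ is Lagrangian. So
\begin{equation}
\beta+\om(V,\d F)+\tfrac12\om(V,\d V)=\d h\label{graph}
\end{equation}
can be solved pointwise for $V$ as a smooth function of $\d h-\beta$, provided $|\d h-\beta|\le\Lambda^{-C}$. By \eqref{liou}, $F+V$ is then Lagrangian, with the required Liouville class.

By \eqref{vol} and \eqref{star}, the equation $(F+V)^*\Im\Om=0$ takes the form $\Delta h=f+q(h)$, where $\Delta$ is the Laplacian of $F^*g$ and $\|f\|_{C^{0,1/2}}\le\Lambda^{C-k}$. Here $q(0)=0$, and $q:C^{2,1/2}\to C^{0,1/2}$ has Lipschitz constant at most $\Lambda^C(\Lambda^{-k}+t)$ on the ball of radius $t\le\Lambda^{-C}$. By the Poincar\'e inequality and Schauder estimates, the inverse of $\Delta$ with zero boundary values has norm at most $\Lambda^C$. For large $k$ the contraction mapping theorem gives a solution with $\|h\|_{C^{2,1/2}}\le\Lambda^{C-k}$, which is smooth by elliptic regularity.
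\end{proof}

When $F$ is Lagrangian and $\beta=0$, we call the immersion $F+V$ defined by \eqref{graph} the {\it graph of\/ $\d h$} over $F$.

\section{Review of previous work}
\label{s3}

\subsection{Special Lagrangian 3-folds}

Harvey and Lawson \cite[\S III.5]{HL} proved that a real analytic isotropic surface in $\C^3$ lies in an SL 3-fold. This gives thin, incomplete examples. They also showed that the normal bundle of a minimal surface in $\R^3$ is special Lagrangian for a suitable phase. We shall use Borisenko's extension of this \cite{Bo}, which is reviewed in \cite[\S 4.2]{Jo}.

\begin{thm}\label{bor}
Let\/ ${\bf x}:\Sigma\to\R^3$ be a minimal immersion with unit normal\/ $\bf n$, and let $\phi:\Sigma\to\R$ be smooth. Then
\[
\Sigma\times\R\longrightarrow\C^3,\qquad (p,q)\longmapsto{\bf x}(p)+i\bigl(\nabla\phi(p)+q\,{\bf n}(p)\bigr)
\]
is a Lagrangian immersion. It pulls $\Re(\d z_1\wedge\d z_2\wedge\d z_3)$ back to $-\Delta\phi\,\d A\wedge\d q$. In particular this form vanishes when $\phi$ is harmonic.
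\end{thm}

The formula for general $\phi$ follows by expanding the determinant. Bryant \cite{Br} and Joyce \cite{Jo} studied all ruled SL 3-folds, and Joyce showed that those with a given asymptotic cone solve a linear equation. These examples are line bundles over surfaces. Other global constructions include Lawlor's necks \cite{La}, the cones of higher genus of Haskins and Kapouleas \cite{HK} and of Heller, Pedit and Ouyang \cite{HPO}, and the bridged cones of Dimler and Gaia \cite{DG}. We know of no earlier construction of complete SL 3-folds in $\C^3$ with arbitrarily prescribed topology.

\subsection{Minimal surfaces and complex curves}

SL surfaces in $\C^2$ are complex curves for another complex structure, so the 2-dimensional versions of our results are known. Every open Riemann surface immerses properly in $\C^2$ \cite{Bi,Nar}. Complete bounded curves were found by Jones \cite{Jon}, and with arbitrary topology by Alarc\'on and L\'opez \cite{AL2}. For minimal surfaces in $\R^3$ see Nadirashvili \cite{Nad}, Ferrer, Mart\'\i n and Meeks \cite{FMM}, and Alarc\'on and L\'opez \cite{AL1}.

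We take our overall strategy from this theory. Enlarging some coordinates while keeping the others nearly fixed is the method of \cite{AL1}. Moving the boundary tangentially to spheres, to gain length in a bounded region, is due to Nadirashvili \cite{Nad}. Attaching discs along the boundary by a rapidly winding map is the Riemann--Hilbert method of Forstneri\v c and Globevnik \cite{FG}. It was applied to complete curves and minimal surfaces in \cite{AF,ADFL}, where long arcs are first attached at the places where the deformation is cut off. Those arguments rest on holomorphic representation formulae. Sections \ref{s5} and \ref{s6} supply a substitute in dimension 3.

\subsection{Holonomic approximation}

The following is the holonomic approximation theorem for microflexible relations, in its relative form, applied to Legendrian immersions into $(\C^3\times\R,\d u-\la)$. See Gromov \cite{Gr} and Eliashberg and Mishachev \cite[Ch.~13, Th.~13.4.1]{EM}.

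\begin{thm}\label{hol}
Let $A$ be a compact polyhedron of dimension at most\/ $2$ in a Riemannian $3$-manifold $W$, and $B\subset A$ a subpolyhedron. Let $(f,u):W\to\C^3\times\R$ be continuous, and let $\Phi:TW\to\C^3$ be continuous, mapping each tangent space isomorphically to a Lagrangian plane. Suppose that near $B$ the maps $f,u$ are smooth, with $\Phi=\d f$ and $f^*\la=\d u$.

Then for each $\ep>0$ there are a diffeomorphism $\psi$, joined to the identity by an $\ep$-small isotopy fixed near $B$, and smooth maps $(G,u')$ near $\psi(A)$, equal to $(f,u)$ near $B$, such that $G^*\la=\d u'$ and $|G-f|+|\d G-\Phi|<\ep$.
\end{thm}

\section{Attaching cells to an SL 3-fold}
\label{s4}

\begin{dfn}
A {\it formal SL immersion} of an oriented 3-manifold $W$ is a pair $(f,\Phi)$ of continuous maps $f:W\to\C^3$ and $\Phi:TW\to\C^3$, such that $\Phi$ maps each tangent space by an oriented linear isomorphism to an SL plane. No relation between $f$ and $\Phi$ is assumed.
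\end{dfn}

The space of such linear maps retracts to ${\rm SU}(3)$, which is simply connected. So there is no obstruction to extending $\Phi$ over cells of dimension at most 2.

\begin{prop}\label{cells}
Let $N$ be a domain in an oriented Riemannian $3$-manifold $W$. Let $A$ be a compact polyhedron of dimension at most\/ $2$, with $N$ and $A$ subcomplexes of a smooth triangulation, and let $\sigma\in H^1(W,\R)$. Let $(f,\Phi)$ be a formal SL immersion of $W$ which near $N$ equals $(F,\d F)$, where $F$ is an SL immersion whose Liouville class is the restriction of $\sigma$.

Then for each $\ep>0$ there are a diffeomorphism $\psi$, joined to the identity by an $\ep$-small isotopy fixed near $N$, and an SL immersion $F'$ of a neighbourhood of $\psi(N\cup A)$, whose Liouville class is the restriction of $\sigma$, such that $|F'-f|+|\d F'-\Phi|<\ep$.
\end{prop}

\begin{proof}
We add the simplices of $A$ one at a time, in order of dimension. After each step we move the remaining simplices by the isotopy, and alter $(f,\Phi)$ slightly so that it agrees with the new solution near the part already treated. So we may suppose that $F$ is an SL immersion near a complex $B$, and that we wish to add a simplex $T$ of dimension $j\le2$ with $T\cap B=\pd T$.

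Represent $\sigma$ by a closed form. Then $F^*\la=\sigma+\d u_1$ near $B$, and $\sigma=\d u_2$ near $T$. Apply Theorem \ref{hol} to $(T,\pd T)$, with $u=u_1+u_2$ near $\pd T$. After moving $T$ slightly, we obtain a Lagrangian immersion $G$ near $B\cup T$, with Liouville class $\sigma$, which equals $F$ near $B$ and is as close as we like to $(f,\Phi)$. In particular its phase function is small, and is zero near $B$.

Choose coordinates $(x,y)\in\R^j\times\R^{3-j}$ near the interior of $T$ in which $T=\{y=0\}$. We look for a formal series $h=\sum_{n\ge2}h_ny_1^n$, with $h_n$ independent of $y_1$, such that the graph of $\d h$ over $G$ has phase zero to infinite order on $\{y_1=0\}$. The term $h_2y_1^2$ changes the phase there by $\pm\arctan(2h_2|\d y_1|^2)$. This determines $h_2$, and $h_2$ is small. Each later $h_n$ is determined by a linear equation in which its coefficient is nonzero. All the $h_n$ vanish near $\pd T$. By Borel's lemma we may therefore replace $G$ by a nearby Lagrangian immersion, with the same properties as before, for which $G^*\Im\Om$ vanishes near $B$ and to infinite order on $T$.

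Let $D$ be a domain formed from a small neighbourhood of $B$ and a $j$-handle with core in $T$. Choose a cut-off function $\chi(x)$ on the handle which is 0 near the attaching region, and equals 1 except where $G$ is already special Lagrangian. For $0<\eta<1$ define an embedding $\iota_\eta:D\to W$ by
\[
\iota_\eta(x,y)=\bigl(x,(1-\chi(x)+\eta\chi(x))y\bigr)
\]
on the handle, and by the inclusion elsewhere. Then $G\circ\iota_\eta$ is bounded in $C^5$, its derivative is bounded below by a multiple of $\eta$, and it pulls $\Im\Om$ back to a form which is $O(\eta^n)$ in $C^3$ for every $n$. Proposition \ref{ift}, with $\Lambda=\eta^{-2}$, gives an SL immersion $G'$ of $D$ for small $\eta$. The map $F'=G'\circ\iota_\eta^{-1}$ is defined near $B\cup T$, and is $C^1$-close to $G$.
\end{proof}

\section{Ruled sheets along the boundary}
\label{s5}

In this section and the next, $\hb>0$ is a small parameter and $\ell=\log(1/\hb)$. A quantity is {\it tame} if it is bounded by a power of $\ell$ as $\hb\to0$. It is {\it negligible} if it is $O(\hb^n)$ for every $n$. We write $D$ for the closed unit disc, with coordinate $w=w_1+iw_2$.

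Let $F$ be a real analytic SL immersion near a domain $N$ with real analytic boundary. Let $S\subset\pd N$ be a closed square in isothermal coordinates $(t,c)$ defined near $S$. Put $e=F_t$ and $J=J_e$. Suppose $\Pi$ is an SL plane which is transverse to $\d F(T_pN)$ for all $p\in S$, and let $\pi$ be the orthogonal projection with kernel $\Pi$.

\begin{prop}\label{sheets}
Given $R,\ep>0$, there are smooth maps $\Psi:S\times D\to\C^3$, defined for small $\hb$, with the following properties.
\begin{itemize}
\item[\rm(i)] For each $c$, the {\rm sheet} $(t,w)\mapsto\Psi(t,c,w)$ is a Lagrangian immersion. The pull-back of\/ $\Im\Om$ to it is negligible, with all its derivatives. Each derivative of\/ $\Psi$ is tame, and so is the inverse of the metric on the sheets.
\item[\rm(ii)] Near $w=0$ the map $\Psi$ is independent of $\hb$, and
\[
\Psi(t,c,w)=F(t,c)+w\cdot{\bf b}+O(|w|^2),\qquad w\cdot{\bf b}:=w_1{\bf b}+w_2J{\bf b},
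\]
where ${\bf b}(t,c)\in e^\perp$ does not lie in $\d F(TN)$.
\item[\rm(iii)] $|\pi(\Psi-F)|<\ep$ and $|\Psi-F|<4R$ everywhere, and $|\Psi-F|>R$ when $|w|=1$.
\end{itemize}
\end{prop}

\begin{proof}
Use unitary coordinates in which $\Pi=i\R^3$. Then $\pi$ is the real part, and $\Im\Om=\pm\Re(\d z_1\wedge\d z_2\wedge\d z_3)$. Write $F=X+iY$ near $S$ in $\pd N$. By transversality $X$ is an immersion. Let $n$ be its unit normal.

For fixed $c$, extend real analytic functions of $t$ to holomorphic functions of $\zeta=t+i\tau$ on a strip $|\tau|\le\delta$. Bj\"orling's formula
\[
{\bf x}(\zeta)=X(0,c)+\Re\int_0^\zeta\bigl(X_t-i\,n\times X_t\bigr)\d\zeta
\]
defines a conformal minimal immersion for small $\delta$, with ${\bf x}=X$ and ${\bf n}=n$ on $\tau=0$. Let $\phi_0$ be the harmonic function with $\phi_0(0)=0$ whose gradient on $\tau=0$ is the part of $Y$ tangent to this minimal surface. That is, $2\pd_\zeta\phi_0$ extends $Y\cdot{\bf x}_t-iY\cdot{\bf x}_\tau$. Let $q_0=Y\cdot n$ on $\tau=0$.

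Let $m(\zeta)$ be the holomorphic extension of $|X_t|$. Let $\chi(\tau)$ be a cut-off function which is 0 for $|\tau|\le\delta/4$ and 1 for $|\tau|\ge\delta/2$. Put
\[
\phi_1=2R\,\chi(\tau)\Re\int_0^\zeta m(\zeta)\frac{\cos(\ell^2\zeta)}{\cosh(\ell^2\delta)}\,\d\zeta,
\qquad
\Psi={\bf x}+i\bigl(\nabla\phi_0+\nabla\phi_1+(q_0+q){\bf n}\bigr).
\]
Here $(\tau,q)$ ranges over the rectangle $|\tau|\le\delta$, $|q|\le3R$, with its corners rounded inside $|q|>2R$. Identify this region with $D$, taking the origin to the origin.

The function $\phi_1$ has tame derivatives. It is harmonic for $|\tau|\ge\delta/2$, and negligible with all its derivatives for $|\tau|\le\delta/2$. So (i) follows from Theorem \ref{bor}. The lower bound on the metric holds because $\Re\Psi={\bf x}$ is a fixed immersion in $(t,\tau)$ and $\pd_q\Psi=i{\bf n}$.

Next,
\[
\Psi-F(t,c)=i\bigl(\nabla\phi_1+q\,{\bf n}\bigr)+O(\delta),
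\]
uniformly in $\hb$, and $\nabla\phi_1$ is orthogonal to $\bf n$. For small $\hb$ we have $|\nabla\phi_1|\le2R+O(\delta)$ everywhere, and $|\nabla\phi_1|=2R+O(\delta)$ on $|\tau|=\delta$. This gives (iii) if $\delta$ is small.

At $w=0$ we have $\Psi=F$. The tangent plane of the sheet there is an SL plane containing $e$. It differs from $\d F(TN)$, as it contains $in\in\Pi$. So it has a basis $e,{\bf b},J{\bf b}$ as in (ii). Replace $w$ by $\bar w$ if necessary. We can then achieve (ii) by a diffeomorphism which preserves $c$, fixes $w=0$ pointwise, and is supported in an arbitrarily small neighbourhood of $w=0$. This does not affect (i) or (iii).
\end{proof}

\section{Moving the boundary of an SL 3-fold}
\label{s6}

Here is the main analytic result of the paper.

\begin{thm}\label{push}
Let $F$ be an SL immersion of a neighbourhood of a domain $N$. Let $P_1,\dots,P_n\subset\pd N$ be smooth closed discs, with disjoint compact neighbourhoods $C_1,\dots,C_n$ in $N$. Let $\Pi_j$ be an SL plane transverse to $\d F(T_pN)$ for all $p\in P_j$, and $\pi_j$ the orthogonal projection with kernel\/ $\Pi_j$. Let $K$ be a compact subset of the interior of $N$, and $R,\ep>0$.

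Then there are a domain $N'\subset N$, isotopic to $N$ by an isotopy fixed near $K$, and an SL immersion $F'$ near $N'$ with the same Liouville class as $F$, such that:
\begin{itemize}
\item[\rm(a)] $\|F'-F\|_{C^1(K)}<\ep$, and $|F'-F|<\ep$ on $N'\setminus\bigcup_jC_j$;
\item[\rm(b)] $|\pi_j(F'-F)|<\ep$ and $|F'-F|<5R$ on $N'\cap C_j$;
\item[\rm(c)] each point of $\pd N'$ either lies in some $C_j$ and has $|F'-F|>R$, or lies within distance $\ep$ of $\pd N\setminus\bigcup_jP_j$.
\end{itemize}
\end{thm}

The proof takes up the rest of the section. The construction near the different discs is the same, and the global step treats them together, so we write as if there were one disc $P$.

\subsection{The spiral}

After moving $\pd N$ slightly inwards we may suppose that it is real analytic. By the Riemann mapping theorem there are isothermal coordinates $(t,c)$ near $P$ with the following property. For some $\nu_1>1$, the squares $S_\nu=[-\nu,\nu]^2$ for $1\le\nu\le\nu_1$ contain $P$ in their interiors, and lie in the interior of the given neighbourhood of $P$, in the region where transversality holds.

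Choose a thin collar $\pd N\times[-2\delta,0]$ missing $K$, with coordinate $s$. Over $S_{\nu_1}$ we take $\pd_s$ normal to $\pd N$ at $s=0$, with $|F_s|=|F_t|$. Changing the sign of $c$ if necessary, we have $F_c=JF_s$ at $s=0$. Define increasing subsets of $N$ by
\[
U_\nu=N\setminus\{(p,s):p\notin S_\nu,\ s>-\delta/\nu\}.
\]

Let $\Psi$ be given by Proposition \ref{sheets} on $S_{\nu_1}$, with $2R$ in place of $R$ replaced throughout by any fixed number slightly larger than $R$, and with $\ep/2$ in place of $\ep$. On the collar over $S_{\nu_1}$ put
\begin{equation}
w=e^{(s+ic)/\hb},\qquad F_0(t,c,s)=F(t,c,s)+\Psi(t,c,w)-\Psi(t,c,0).\label{spiral}
\end{equation}
Multiply $w$ by a cut-off function of $s/\hb\ell^2$ which is 1 for $|s|\le\hb\ell^2$ and 0 for $|s|\ge2\hb\ell^2$. As $e^{-\ell^2}$ is negligible, so are all the terms this introduces, and we shall not display them. Then $F_0=F$ for $|s|\ge2\hb\ell^2$, and $F_0$ extends by $F$ to $U_{\nu_1}$.

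Where $|w|\ll\hb$, the map $F_0$ is close to $F$. Where $|w|\gg\hb$, it winds through the sheets, with $c$ increasing by $2\pi\hb$ on each turn. In between it is modelled on the product of a line and a complex curve $\zeta\mapsto(\zeta,e^\zeta)$. To measure errors we use
\[
r=\hb+|w|,\qquad\rho=r+|s|,\qquad
e_1=\pd_t,\quad e_2=\frac\hb r\,\pd_s,\quad e_3=\frac\hb r\,\pd_c.
\]
Away from the collar over the square we take $\rho$ comparable to 1, and use fixed frames. A {\it layer} is a region $|s|\le\hb\ell^k$. In a layer, $\rho/r$ is tame.

\begin{dfn}
A family of functions $u$ on $U_\nu$, depending on $\hb$, is $\cO(1)$ if the following hold.
\begin{itemize}
\item Over the square, $u(t,c,s)=\tilde u(t,c,s,c/\hb)$, where $\tilde u(t,c,s,\theta)$ has period $2\pi$ in $\theta$ and is independent of $\theta$ outside some layer.
\item Each derivative of $\tilde u$ with respect to $\pd_t,\pd_c,\pd_\theta$ and $(\hb+|s|)\pd_s$, of any order $\ge0$, is tame.
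\item Away from $\pd N$, each derivative of $u$ is tame.
\end{itemize}
We write $u=\cO(f)$ if $u/f=\cO(1)$. For tensors this refers to the components in the frame $e_1,e_2,e_3$. We regard $\tilde u$ as part of the data, with $\tilde w=e^{s/\hb+i\theta}$.
\end{dfn}

Thus $\cO$ allows for powers of $\ell$. On $\tilde u$, the vector field $e_3$ acts as $r^{-1}\pd_\theta+(\hb/r)\pd_c$. It follows that if $u=\cO(\rho^k)$ then $\d u=\cO(\rho^{k-1})$, while $\pd_tu$ and $\pd_c\tilde u$ are still $\cO(\rho^k)$. From now on $\Delta$, $\dv$ and $*$ refer to the metric $F_0^*g$. In the next lemma $F_s$ and $F_c$ are evaluated at $s=0$, and $m=|F_s+\hb^{-1}w\cdot{\bf b}|$.

\begin{lem}\label{approx}
For small $\hb$ the map $F_0$ is an immersion, and the metric $F_0^*g$ and its inverse are $\cO(1)$. We have $F_0^*\om=\cO(\hb)$ and $F_0^*\Im\Om=\cO(\hb)$. There is a $1$-form $\beta_0=\cO(\hb\rho)$ such that $F_0^*\la-F^*\la-\beta_0$ is exact. If\/ $\d u=\cO(1)$, then over the square
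\begin{equation}
\Delta u=m^{-2}(\pd_s^2+\pd_c^2)u+\cO(1).\label{model}
\end{equation}
\end{lem}

\begin{proof}
Write $\Psi_w$ for the real derivative of $\Psi$ in $w$. In a layer, up to terms $\cO(\hb)$, the vectors $\d F_0(e_j)$ are
\begin{equation}
\Psi_t,\qquad r^{-1}\bigl(\hb F_s+\Psi_w(w)\bigr),\qquad r^{-1}\bigl(\hb F_c+\Psi_w(iw)\bigr).\label{frame}
\end{equation}
Where $|w|\ge\hb^{1/2}$, this differs by $\cO(\hb/r)$ from a frame of the sheet. Throughout the collar over the square,
\begin{equation}
\bigl(\d F_0(e_1),\d F_0(e_2),\d F_0(e_3)\bigr)=(e,v,Jv)+\cO(\rho),\qquad v=r^{-1}(\hb F_s+w\cdot{\bf b}).\label{core}
\end{equation}
The vectors $F_s$ and $\bf b$ are independent over $J$, so $|v|$ is bounded above and below. Outside a layer $F_0=F$. These three descriptions prove the first claim. They also show that $m$ is comparable to $r/\hb$.

Evaluate $\om$ and $\Im\Om$ on \eqref{frame}, and expand in the explicit factor $\hb$. The terms without this factor are negligible, by Proposition \ref{sheets}(i). The other terms vanish if $\Psi_t$ and $\Psi_w$ are replaced by their values at $w=0$, because $e,v,Jv$ span an SL plane for all values of $\hb$ and $w$. This replacement changes them by $\cO(|w|\hb/r)=\cO(\hb)$. So $F_0^*\om$ and $F_0^*\Im\Om$ are $\cO(\hb)$.

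The form $F_0^*\om$ is supported in a layer. Define its primitive by
\[
\beta_0=\int_{-2\delta}^s\iota_{\pd_s}F_0^*\om\,\d s.
\]
Then $\beta_0(\pd_s)=0$. Also $\beta_0(\pd_t)=\cO(\hb r)$ and $\beta_0(\pd_c)=\cO(r^2)$, as these are integrals across the layer of terms $\cO(r)$ and $\cO(r^2/\hb)$. Hence $\beta_0=\cO(\hb\rho)$. The form $F_0^*\la-F^*\la-\beta_0$ is closed, and vanishes on $N\setminus\{s>-\delta\}$, to which $U_\nu$ retracts. So it is exact.

Finally, \eqref{core} gives
\[
F_0^*g=|e|^2\d t^2+m^2(\d s^2+\d c^2)+\cO(\rho).
\]
If $\d u=\cO(1)$, the last term contributes $\cO(1)$ to $\Delta u$. So do the terms involving $\pd_t$, and those involving derivatives of $|e|$. This proves \eqref{model}.
\end{proof}

\subsection{The linear equation}

\begin{lem}\label{linear}
Let $1\le\nu'<\nu<\nu_1$, and let $f=\cO(\rho^{-1})$ on $U_\nu$. Then there is a function $h$ on $U_{\nu'}$ with
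\[
\d h=\cO(1)\quad\text{and}\quad\Delta h=f+\cO(\hb^{1/2}\rho^{-1}).
\]
If $f=\cO(1)$, we can also arrange that $\d h-\om({\bf v},\d F_0)=\cO(\rho)$ for some ${\bf v}:U_{\nu'}\to\C^3$ with ${\bf v}=\cO(1)$ and $\d{\bf v}=\cO(1)$.
\end{lem}

\begin{proof}
We solve three model problems in turn, decreasing $\nu$ slightly each time. Functions constructed over the square are extended by multiplying by a fixed cut-off function of $(t,c,s)$. On the smaller set $U_\nu$ this cut-off varies only where $\rho$ is bounded below, so the errors it causes are $\cO(1)$ and are supported away from $\pd N$.

We use the following form of the Schauder estimate. A tame function whose first derivatives are bounded by a power of $1/\hb$ has tame $C^{0,1/\ell}$ norm. The Schauder constant for exponent $1/\ell$ is polynomial in $\ell$ and in the bounds for the metric. So the solution of the Dirichlet problem with such a right hand side, for a metric with tame bounds, has tame $C^{2,1/\ell}$ norm.

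\medskip\noindent{\it Step 1: reduction to $f=\cO(1)$.} For each $(t,c)$ we solve
\[
(\pd_s^2+\hb^{-2}\pd_\theta^2)\tilde h_1=m^2\tilde f=\cO(r^2\hb^{-2}\rho^{-1})
\]
by Fourier series in $\theta$.

For the constant mode, integrate twice from $s_0=-\hb\ell$, where $|w|=\hb$. The right hand side is $\cO(|w|\hb^{-2})$ for $s\ge s_0$ and $\cO(\rho^{-1})$ for $s\le s_0$, so the solution is $\cO(\rho)$.

For a mode $k\ne0$, put $\sigma=s/\hb$. The equation is $(\pd_\sigma^2-k^2)h_k=f_k$, where $f_k=\cO(r)$ is supported in a layer and decays rapidly in $k$. Solve it by convolution over $\sigma\le0$ with $-e^{-|k\sigma|}/2|k|$. The sum of these modes is $\cO(r)$. It decays exponentially in $\sigma$ beyond the layer, so we may cut it off in a larger layer with negligible error.

Thus $h_1=\cO(\rho)$, and $\d h_1=\cO(1)$. The operator $\pd_c^2$ in \eqref{model} acts on $\tilde h_1$ as $(\pd_c+\hb^{-1}\pd_\theta)^2$. The terms we have omitted contribute
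\[
m^{-2}\bigl(2\hb^{-1}\pd_c\pd_\theta+\pd_c^2\bigr)\tilde h_1=\cO(1).
\]
So $\Delta h_1-f=\cO(1)$, and we may now suppose $f=\cO(1)$. If this held to begin with, we omit Step 1.

Note that a term $\cO(1)$ supported where $\rho$ is at most a constant times $\hb^{1/2}$ is $\cO(\hb^{1/2}\rho^{-1})$, and so is an acceptable error. Note also that any function of the form
\begin{equation}
h=a_0(t,c)+a_1(t,c)\,s+\Re\bigl(a_2(t,c)\,w\bigr)+\cO(\rho^2),\label{exp}
\end{equation}
where the $a_j$ have tame derivatives, satisfies $\d h=\cO(1)$ and $\Delta h=\cO(1)$. This follows from \eqref{model}, since $w$ is holomorphic in $s+ic$.

\medskip\noindent{\it Step 2: the sheets.} Multiply $\tilde f$ by a cut-off function of $|w|/\hb^{1/2}$ which is 1 for $|w|\ge\hb^{1/2}$ and 0 for $|w|\le\hb^{1/2}/2$, and by a fixed cut-off function of $t$. Regard the result as a function $f_S(t,c,w)$ on $S_{\nu}\times D$. Choose a fixed smooth domain in the $(t,w)$ variables which contains $[-\nu,\nu]\times D$. For each $c$, solve $\Delta_cu=f_S$ on this domain with zero boundary values, where $\Delta_c$ is the Laplacian of the sheet.

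Away from $w=0$, all derivatives of $u$ are tame. Differentiate the equation in $c$, and near $w=0$ also in $t$. By induction, the Schauder estimate shows that every $\pd_t^j\pd_c^ku$ has tame $C^2$ norm in $(t,w)$. Taylor's theorem, followed by interior estimates on balls of radius $|w|/2$, gives
\[
u=a_0(t,c)+\Re\bigl(a_2(t,c)w\bigr)+\cO(|w|^2).
\]
Define $h_2=u(t,c,w)$, with $w$ as in \eqref{spiral}. It has the form \eqref{exp}, so $\d h_2$ and $\Delta h_2$ are $\cO(1)$.

Where $|w|\ge\hb^{1/2}$, the metric $F_0^*g$ differs from that of the sheet by $\cO(\hb/r)$, by \eqref{frame}, and $e_3$ differs from $r^{-1}\pd_\theta$ by $(\hb/r)\pd_c$. So in this region
\[
\Delta h_2=\Delta_cu+\cO(\hb r^{-2})=f+\cO(\hb^{1/2}\rho^{-1}).
\]
Therefore $f-\Delta h_2$ is the sum of an acceptable error and a term $f_N=\cO(1)$ which vanishes for $|s|\le\hb^{1/2}$. In particular $f_N$ is independent of $\theta$.

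\medskip\noindent{\it Step 3: the original $3$-fold.} Extend $f_N$ to all of $N$ using a fixed cut-off function. Solve $\Delta_Nh_3=f_N$ with $h_3|_{\pd N}=0$, where $\Delta_N$ is the Laplacian of $F^*g$. The argument of Step 2, now with derivatives tangent to $\pd N$, gives
\[
h_3=a_1(t,c)\,s+\cO\bigl((\hb+|s|)^2\bigr)
\]
over the square. So $h_3$ has the form \eqref{exp}.

Outside a layer, $\Delta=\Delta_N$ and $\Delta h_3=f_N$. In the layer, where $|w|\le\hb^{1/2}$, the term $\Delta h_3=\cO(1)$ is an acceptable error. Where $|w|\ge\hb^{1/2}$ we have $h_3=\cO(\hb)$, so $\Delta h_3=\cO(\hb\rho^{-2})$, which is acceptable too. Thus $h=h_1+h_2+h_3$ proves the first claim.

\medskip
If $f=\cO(1)$ then $h=h_2+h_3$ has the form \eqref{exp}. The five vectors $F_t,F_c,F_s,{\bf b},J{\bf b}$ at $s=0$ are linearly independent. So we can choose ${\bf v}(t,c)$, with tame derivatives, such that
\[
\om({\bf v},F_t)=\pd_ta_0,\quad\om({\bf v},F_c)=\pd_ca_0,\quad\om({\bf v},F_s)=a_1,\quad\om({\bf v},w\cdot{\bf b})=\Re(a_2w)
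\]
for all $w$. Comparing \eqref{exp} with \eqref{core} on each $e_j$ gives $\d h-\om({\bf v},\d F_0)=\cO(\rho)$. Extend $\bf v$ by a cut-off function.
\end{proof}

\subsection{The nonlinear equation}

For a 1-form $\alpha$ put $V_\alpha=-i\,\d F_0(\alpha^\sharp)$, so that $\om(V_\alpha,\d F_0)=\alpha$. If $\alpha=\cO(\hb^b\rho^k)$, then $V_\alpha=\cO(\hb^b\rho^k)$ and $\d V_\alpha=\cO(\hb^b\rho^{k-1})$.

By Lemma \ref{approx}, the tangent planes of $F_0$ are special Lagrangian up to $\cO(\hb)$. So \eqref{star} holds for $F_0$ up to a term $\cO(\hb)V$. For $V=\cO(\hb^b)$, the linear term in \eqref{vol} is therefore
\begin{equation}
*\,\d\bigl(\Im\Om(V,\d F_0,\d F_0)\bigr)=-\dv\om(V,\d F_0)+\cO(\hb^{b+1}\rho^{-1}).\label{lin}
\end{equation}

\begin{lem}\label{iterate}
For each $b=\frac32,2,\frac52,\dots$ there are $\nu>1$, a map $V:U_\nu\to\C^3$ and a $1$-form $\beta$ on $U_\nu$, such that $(F_0+V)^*\la-F^*\la-\beta$ is exact and
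\[
V=\cO(\hb),\quad\d V=\cO(\hb^{1/2}),\quad\beta=\cO(\hb^b),\quad E:=*(F_0+V)^*\Im\Om=\cO(\hb^b\rho^{-1}).
\]
\end{lem}

\begin{proof}
First let $b=\frac32$. The function $f=*F_0^*\Im\Om+\dv\beta_0$ is $\cO(\hb)$. Applying Lemma \ref{linear} to $f/\hb$ gives $h$ and $\bf v$, where $\bf v$ and $\d{\bf v}$ are $\cO(\hb)$ and $\Delta h=f+\cO(\hb^{3/2}\rho^{-1})$. Put
\[
\alpha=\d h-\beta_0-\om({\bf v},\d F_0)=\cO(\hb\rho),\qquad V={\bf v}+V_\alpha.
\]
Then $V$ and $\d V$ are $\cO(\hb)$, and $\om(V,\d F_0)=\d h-\beta_0$. By \eqref{liou} we may take $\beta=\frac12\om(V,\d V)=\cO(\hb^2)$. By \eqref{vol} and \eqref{lin},
\[
E=f-\Delta h+\cO(\hb^2\rho^{-1})=\cO(\hb^{3/2}\rho^{-1}).
\]
The term $\bf v$ is needed here. The first correction is as large as the pitch of the spiral, and has small derivative only because it is locally close to a translation.

Now suppose the lemma holds for some $b\ge\frac32$. The function $f=E+\dv\beta$ is $\cO(\hb^b\rho^{-1})$. Lemma \ref{linear} gives $h$ with $\d h=\cO(\hb^b)$ and $\Delta h=f+\cO(\hb^{b+1/2}\rho^{-1})$. Put $V'=V_{\d h-\beta}$. Then $V'=\cO(\hb^b)$ and $\d V'=\cO(\hb^b\rho^{-1})$. As $\rho\ge\hb$, we also have $\d V'=\cO(\hb^{1/2})$.

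Replace $V$ by $V+V'$. By \eqref{liou}, applied to $F_0+V$ and $V'$, we may replace $\beta$ by
\[
\om(V',\d V)+\tfrac12\om(V',\d V')=\cO(\hb^{b+1/2}).
\]
The term $Q$ in \eqref{vol} changes by $\cO(\hb^{1/2}\cdot\hb^b\rho^{-1})$. So by \eqref{lin}, $E$ is replaced by
\[
E-\Delta h+\dv\beta+\cO(\hb^{b+1/2}\rho^{-1})=\cO(\hb^{b+1/2}\rho^{-1}).
\]
This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{push}]
Choose a smooth function $\gamma:\pd N\to[0,\delta]$ which is 0 on $P$ and equals $\delta$ outside the interior of $S_1$. Let $N'$ be $N$ with the set $\{(p,s):s>-\gamma(p)\}$ removed. This is a domain in $U_1$, independent of $\hb$.

In fixed coordinates on $N'$, each derivative costs at most a factor $\hb^{-1}$ times a power of $\ell$. So $F_0+V$ satisfies the first hypotheses of Proposition \ref{ift} with $\Lambda=\hb^{-7}$. If we take $b$ large in Lemma \ref{iterate}, it satisfies the last one too. For small $\hb$ we obtain an SL immersion $F'$ of $N'$ with the Liouville class of $F$. As $\hb\to0$ we have $F'-F_0\to0$ uniformly on $N'$, and in $C^1$ on $K$.

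The map $F_0-F=\Psi(t,c,w)-\Psi(t,c,0)$ is supported in a layer over the square. So (a) holds, and (b) follows from Proposition \ref{sheets}(iii). The points of $\pd N'$ over $P$ have $s=0$ and $|w|=1$, so $|F'-F|>R$ there. The other points of $\pd N'$ are within $\ep$ of $\pd N\setminus P$ if $\delta$ is small. This gives (c). Finally, shrink $N'$ slightly so that $F'$ is defined near it.
\end{proof}

\section{Main results}
\label{s7}

Theorem \ref{push} moves only the part of the boundary lying over some discs. To move all of it, we first use Proposition \ref{cells} to build walls between the discs.

\begin{prop}\label{step}
Let $F$ be an SL immersion near a domain $N$ in an oriented $3$-manifold, and let $\ep>0$. In each of the following cases there are a domain $N'$, obtained from $N$ by adding an outer collar, and an SL immersion $F'$ near $N'$, which has the same Liouville class as $F$, satisfies $\|F'-F\|_{C^1(N)}<\ep$, and has the stated properties.
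\begin{itemize}
\item[\rm(i)] Suppose $|F|>R>0$ on $\pd N$, and let $R'>0$. Then $|F'|>R/2$ on $N'\setminus N$, and $|F'|>R'$ on $\pd N'$.
\item[\rm(ii)] Suppose $|F|<R$ on $N$, and let $\eta>0$. Then $|F'|^2<R^2+26\eta^2$ on $N'$, and every path in $N'$ from $N$ to $\pd N'$ has $F'$-length greater than $\eta/2$.
\end{itemize}
\end{prop}

\begin{proof}
Fix $\ep_0>0$, small compared with $R$, and in case (ii) small in terms of $R$ and $\eta$. Every vector in $\C^3$ is orthogonal to some SL plane, and the SL planes transverse to a given one are dense. So we can find a fine triangulation of $\pd N$, with a point $p_j$ and an SL plane $\Pi_j$ for each triangle $T_j$, such that near $T_j$
\begin{equation}
|F-F(p_j)|<\ep_0,\quad|F-\pi_jF|<\ep_0,\quad|\pi_jv|\ge3\kappa|v|\ \text{ for }v\in\d F(TN).\label{tri}
\end{equation}
Here $\kappa>0$ is a constant. Let $\Gamma$ be the 1-skeleton.

Choose an outer collar $\pd N\times[0,2]$, with coordinate $a$, such that $\pd_a$ is the unit normal along $\pd N$. Given positive functions $\mu(a),L(a)$ with $\mu(0)=L(0)=1$, define a formal SL immersion on the collar by
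\[
f(p,a)=\mu(a)F(p),\qquad\Phi_{(p,a)}(v+\xi\pd_a)=\d F_p\bigl(v+L(a)\xi\,\pd_a\bigr)\quad\text{for }v\in T_p\pd N.
\]
Alter it slightly near $a=0$, so that it agrees with $(F,\d F)$ near $N$. Apply Proposition \ref{cells} with $A=\Gamma\times[0,1]$. This gives $\psi$ and an SL immersion $F_1$ near $\psi(N\cup A)$, with $(F_1,\d F_1)$ as close as we like to $(f,\Phi)$.

Choose a smooth function $u:\pd N\to(0,1]$ which is 1 on $\Gamma$ and very small outside a thin neighbourhood of $\Gamma$. We arrange that $\{u\le\frac12\}$ consists of one smooth closed disc in each triangle, and that $F_1$ is defined near the domain
\[
N_1=\psi\bigl(N\cup\{(p,a):a\le u(p)\}\bigr).
\]
Let $P_j\subset\pd N_1$ be the image under $\psi$ of the graph of $u$ over the disc in $T_j$. Let $C_j$ be disjoint thin neighbourhoods of the $P_j$ in $N_1$, missing $N$. By \eqref{tri}, we have $|\pi_jv|\ge2\kappa|v|$ on the tangent planes of $F_1$ near $C_j$.

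We now apply Theorem \ref{push} to $F_1$ on $N_1$, with $K=N$, with a constant $R_1$ in place of $R$, and with a very small $\ep_1$ in place of $\ep$. Call the result $N',F'$. By part (c) of that theorem, a point of $\pd N'$ is of one of two kinds. Either it lies in some $C_j$ and has $|F'-F_1|>R_1$, or it has $a>\frac13$.

\medskip\noindent{\it Case \rm(i).} Take $L=1$, and take $\mu$ increasing with $\mu(\frac13)R/2>R'$. If $\ep_0<R/8$ and the approximation is good enough, then $|F_1|>\frac34\mu(a)R$ on $N_1\setminus N$, and $|\pi_jF_1|>\frac34\mu(a)R$ on $C_j$. Parts (a) and (b) of Theorem \ref{push} give $|F'|>\frac12\mu(a)R$ on $N'\setminus N$. This proves the first claim, and also the second at boundary points of the second kind. For those of the first kind, take $R_1>R'+\max|F_1|$.

\medskip\noindent{\it Case \rm(ii).} Take $\mu=1$ and $R_1=\eta$. On $C_j$, the map $F_1$ is within $2\ep_0$ of $F(p_j)$, and $|F_1-\pi_jF_1|<2\ep_0$. So by Theorem \ref{push}(b),
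\[
|F'|^2=|\pi_jF'|^2+|F'-\pi_jF'|^2<(R+3\ep_0)^2+(5\eta+2\ep_0)^2<R^2+26\eta^2
\]
there. Elsewhere $F'$ is close to $F_1$, and the bound is clear.

Consider a path from $N$ to a boundary point of the first kind, lying in $C_j$. Where the path last enters $C_j$, the map $F'$ is within $3\ep_0$ of $F(p_j)$, by Theorem \ref{push}(a) and continuity. At the end point it is at least $\eta-2\ep_0$ from $F(p_j)$. So the length is at least $\eta-5\ep_0>\eta/2$.

For points of the second kind we use $L$. Let $d_1$ be the distance function of $F_1^*g$ on $N_1$. By taking $L$ large on $[\frac16,\frac13]$, we can make the $d_1$-distance from $N$ to $\{a\ge\frac13\}$ exceed $1+\eta/\kappa$. This does not affect $\kappa$.

Having constructed $F_1$, choose $r_0\in(0,1)$, less than the $d_1$-distance between any two of the $C_j$, so small that the following holds whenever $d_1(x,x')=r_0$. We have $|F_1(x)-F_1(x')|\ge\kappa r_0$, and if $x$ or $x'$ lies in $C_j$ then $|\pi_jF_1(x)-\pi_jF_1(x')|\ge\kappa r_0$. Now take $\ep_1<\kappa r_0/4$. Then Theorem \ref{push}(a),(b) give $|F'(x)-F'(x')|\ge\kappa r_0/2$ for all such $x,x'\in N'$.

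A path from $N$ to $\{a\ge\frac13\}$ contains more than $\eta/\kappa r_0$ successive arcs whose end points are at $d_1$-distance $r_0$. So its $F'$-length exceeds $\eta/2$.
\end{proof}

We call a domain $K$ in a noncompact 3-manifold $M$ a {\it Runge domain} if no component of $M\setminus K$ is relatively compact. The empty set is allowed.

\begin{thm}\label{proper}
Let $M$ be a connected, noncompact, oriented $3$-manifold, and $\sigma\in H^1(M,\R)$. Let $K\subset M$ be a Runge domain, and $F$ an SL immersion near $K$ with Liouville class $\sigma|_K$. Then for each $\ep>0$ there is a proper SL immersion $F':M\to\C^3$ with Liouville class $\sigma$ and $\|F'-F\|_{C^1(K)}<\ep$.

In particular, a connected $3$-manifold admits a proper SL immersion into $\C^3$ if and only if it is noncompact and orientable.
\end{thm}

\begin{proof}
If $K$ is empty, replace it by a small ball, immersed in an SL plane. After a small translation we may suppose $|F|>R_0>0$ on $\pd K$. Put $R_j=R_0+j$. Choose an exhaustion $K=K_0\subset K_1\subset\cdots$ of $M$ by Runge domains, each in the interior of the next. Every component of $K_{j+1}\setminus K_j$ meets $\pd K_{j+1}$. So $K_{j+1}$ is a regular neighbourhood of $K_j\cup A_j$, for some polyhedron $A_j$ of dimension at most 2 which misses the interior of $K_j$.

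We construct SL immersions $F_j$ near $K_j$, with $F_0=F$, such that $F_j$ has Liouville class $\sigma|_{K_j}$ and $|F_j|>R_j$ on $\pd K_j$. Suppose $F_j$ is given. Both ${\rm SU}(3)$ and $\{|z|>R_j\}$ are connected and simply connected. So $(F_j,\d F_j)$ extends to a formal SL immersion $(f,\Phi)$ near $K_j\cup A_j$, with $|f|>R_j$ on $A_j$. Proposition \ref{cells} gives an SL immersion near a small regular neighbourhood $N$ of $\psi(K_j\cup A_j)$, which has norm greater than $R_j$ outside the interior of $K_j$.

Apply Proposition \ref{step}(i) to $N$, with $R=R_j$ and $R'=R_{j+1}$. The resulting domain $N'$ is again a regular neighbourhood of $\psi(K_j\cup A_j)$. So it is the image of $K_{j+1}$ under a diffeomorphism of $M$ which is isotopic to the identity and fixed near $K_j$. Composing with this diffeomorphism gives $F_{j+1}$. It satisfies
\[
\|F_{j+1}-F_j\|_{C^1(K_j)}<\ep_j\quad\text{and}\quad|F_{j+1}|>R_j/2\ \text{ on }K_{j+1}\setminus K_j,
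\]
where $\ep_j$ is as small as we like.

If the $\ep_j$ decrease fast enough, then $F_j$ converges in $C^1$ on compact sets to an immersion $F'$. It is special Lagrangian, has Liouville class $\sigma$, and is within $\ep$ of $F$ in $C^1(K)$. It is proper, as $|F'|>R_j/2-1$ on $K_{j+1}\setminus K_j$.

Being a $C^1$ SL immersion, $F'$ is real analytic for some atlas which is $C^1$-compatible with the given one. By Whitney's approximation theorem, we can make it smooth by composing with a $C^1$ diffeomorphism of $M$ arbitrarily close to the identity.
\end{proof}

The hypothesis that the Liouville class of $F$ extends to $M$ is necessary for approximation. This is because the image of $H^1(M,\R)$ in the finite-dimensional space $H^1(K,\R)$ is closed.

\begin{thm}\label{bounded}
Let $M,\sigma,K,F$ and $\ep$ be as in Theorem \ref{proper}, and let $B\subset\C^3$ be an open ball containing $F(K)$. Then there is a complete SL immersion $F':M\to\C^3$ with $F'(M)\subset B$, with Liouville class $\sigma$, and with $\|F'-F\|_{C^1(K)}<\ep$.

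In particular, every connected, noncompact, oriented $3$-manifold admits a complete, bounded SL immersion into $\C^3$.
\end{thm}

\begin{proof}
Again we may suppose $K$ is nonempty, and that $B$ has centre 0. Choose $R_0$ less than the radius of $B$, with $|F|<R_0$ on $K$. Put $\eta_j=\eta_0/(j+1)$ and $R_{j+1}^2=R_j^2+26\eta_j^2$. Take $\eta_0>0$ so small that $\lim_jR_j$ is less than the radius of $B$.

We repeat the previous proof, now keeping $|F_j|<R_j$ on $K_j$. At each stage we choose the extension $f$ with values in the ball of radius $R_j$, and use Proposition \ref{step}(ii) with $\eta=\eta_j$. Then every path in $K_{j+1}$ from $K_j$ to $\pd K_{j+1}$ has $F_{j+1}$-length greater than $\eta_j/2$.

If the $\ep_j$ decrease fast enough, the limit $F'$ is an SL immersion into $B$ for which these paths have length at least $\eta_j/4$. A divergent path in $M$ crosses all but finitely many of the regions $K_{j+1}\setminus K_j$, and $\sum_j\eta_j=\infty$. So $F'$ is complete. We make it smooth as before.
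\end{proof}

\section{Examples and remarks}
\label{s8}

Theorem \ref{proper} applies to every knot complement in the 3-sphere, to every closed orientable 3-manifold with a point removed, to the Whitehead manifold, and to manifolds with infinitely generated fundamental group or a Cantor set of ends. Taking $\sigma=0$, each of them is an exact SL 3-fold, properly immersed in $\C^3$. The image of such an immersion is a calibrated integral current without boundary, and so is volume-minimizing in $\R^6$.

Taking $M$ to be a domain $K$ with an open collar attached gives the following.

\begin{cor}
Let $K$ be a compact, connected $3$-manifold with boundary, and $F$ an SL immersion of a neighbourhood of $K$. Then $F|_K$ is a $C^1$ limit of restrictions of proper SL immersions of the manifold $K\cup(\pd K\times[0,\infty))$. The same holds with `complete and bounded' in place of `proper'.
\end{cor}

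Products of SL immersions are special Lagrangian. So Theorem \ref{bounded} and Jones' curves \cite{Jon} give:

\begin{cor}
For every $m\ge2$ there is a complete, bounded SL immersion of $\R^m$ into $\C^m$.
\end{cor}

Our examples are immersed, and we do not claim that they are embedded. Two 3-folds in $\C^3$ can cross stably, and Floer theory restricts exact Lagrangian embeddings, so the embedded problem is of a different nature. The construction also gives no control of volume growth. Which 3-manifolds occur as asymptotically conical SL 3-folds is not decided by these methods.

\end{document}
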